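\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem*{theoremA}{Theorem A}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}

\title[Finiteness of special Lagrangian spheres]{\textbf{FINITENESS OF SPECIAL LAGRANGIAN SPHERES AND BOHR--SOMMERFELD CYCLES}}
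\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed Calabi--Yau manifold with integral K\"ahler class contains at most $\exp(CV^2)$ embedded Bohr--Sommerfeld special Lagrangian submanifolds of volume at most $V$. In particular, if the K\"ahler class is rational, every homology class contains only finitely many embedded special Lagrangian spheres. The result holds in all dimensions and requires no genericity. The proof distinguishes the submanifolds by complexes of sheaves over $\mathbb F_2$ on a fixed finite polyhedron, whose size is controlled by Crofton's inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper concerns the finiteness problem that underlies attempts to count special Lagrangian submanifolds of a Calabi--Yau manifold.

By McLean's theorem \cite{McL98}, the deformations of a closed special Lagrangian $L$ form a manifold of dimension $b_1(L)$. Special Lagrangian homology spheres of dimension at least two are therefore isolated, and Joyce \cite{Joy02} proposed an invariant of Calabi--Yau threefolds that counts them in a given homology class. Tyurin \cite{Tyu99} considered special Lagrangians of any topology that satisfy the Bohr--Sommerfeld condition, which cuts each moduli space down to a discrete set. Both counts presuppose that a discrete set is finite. The difficulty is that a sequence of special Lagrangians in one homology class is only known to subconverge to an integral current. This current may be singular and may have multiplicity, and there is no general description of the smooth special Lagrangians near it. For spheres in a Ricci-flat K3 surface, hyperk\"ahler rotation settles the question. In dimension at least three, finiteness was, to our knowledge, open even for embedded spheres.

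The closest earlier results come from Floer theory. Thomas and Yau \cite{TY02} showed that, when Floer cohomology is defined, a Hamiltonian isotopy class contains at most one special Lagrangian. Their argument was developed in \cite{IJO16} and \cite{Li22}. Abouzaid and Imagi \cite{AbI21} used it to study special Lagrangians close to a given smooth one, under assumptions on its fundamental group. These results compare submanifolds that are already known to be Floer-theoretically isomorphic, or to lie near a smooth limit. They give no bound on the number of isomorphism classes that occur.

We obtain such a bound from the volume alone, without analyzing any limit. That Crofton's inequality turns a volume bound into a bound on filtered Floer-type invariants is an idea of \c{C}ineli, Ginzburg and G\"urel \cite{CGG24}. The approximation of Lagrangians by finite algebraic data is studied by Ambrosioni, Biran and Cornea \cite{ABC26}, and that of sheaves by Kashiwara and Schapira \cite{KS18}. We work with sheaves, following Tamarkin \cite{Tam18}, Guillermou \cite{Gui23} and Asano--Ike \cite{AsI23}. The coefficient field is finite, so that data of bounded size can take only finitely many values.

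\subsection{Main results}
Let $(X,\omega)$ be a closed connected K\"ahler manifold of complex dimension $n\geq1$, with a nowhere vanishing holomorphic $n$-form $\Omega$. The metric need not be Ricci-flat. All Lagrangian submanifolds of $X$ are closed, connected and embedded. A Lagrangian $L$ is \emph{special}, of phase $\theta\in[0,\pi)$, if $\operatorname{Im}(e^{-i\theta}\Omega)|_L=0$.

When $[\omega]$ is integral, we fix a principal $\R/\Z$-bundle $Y\to X$ with a connection form $\alpha$ such that $d\alpha$ is the pull-back of $\omega$. This connection is flat over every Lagrangian.

\begin{definition}
A Lagrangian $L\subset X$ is \textbf{Bohr--Sommerfeld} if $Y|_L$ has trivial holonomy.
\end{definition}

\begin{theoremA}
Assume that $[\omega]$ is integral. There is a constant $C=C(X,\omega,\Omega,Y,\alpha)$ such that, for every $V\geq1$, the number of Bohr--Sommerfeld special Lagrangians in $X$ of volume at most $V$, of all phases together, is at most $e^{CV^2}$.
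\end{theoremA}

\begin{corollary}\label{cor:spheres}
Assume that $[\omega]$ is rational, and let $m\geq1$. Every class in $H_n(X;\Z)$ contains only finitely many special Lagrangians $L$ with $m\cdot H_1(L;\Z)=0$. In particular, for $n\geq2$, it contains only finitely many special Lagrangian spheres, integral homology spheres, and simply connected special Lagrangians.
\end{corollary}

Thus these submanifolds cannot degenerate at all while their volume stays bounded. Theorem A also shows that a special Lagrangian fibration has only finitely many smooth Bohr--Sommerfeld fibers, whatever its singularities.

\begin{remark}
Joyce's proposal involves all rational homology spheres. Corollary \ref{cor:spheres} shows that an infinite sequence of embedded ones in a fixed class must have $|H_1(L;\Z)|\to\infty$, but does not exclude such a sequence. We do not treat immersed submanifolds or irrational K\"ahler classes, and we make no claim about deformation invariance of the counts.
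\end{remark}

Theorem A is deduced from a statement in $T^*\R^M=\C^M$, $M\geq2$. We write $z=x+i\xi$, $\lambda=\xi\cdot dx$ and $\omega_0=-d\lambda$. Gradings, and degrees of intersection points, are recalled in Section \ref{sec:gradings}.

\begin{definition}\label{def:admissible}
Fix $c,R,b>0$. A Lagrangian $A\subset\{|x|<R,\ |\xi|<R\}$ is \textbf{admissible} if it is closed, connected and embedded, the periods of $\lambda|_A$ lie in $2c\Z$, and it is equipped with a grading $\beta$ such that $|\beta|\leq b$. An ordered pair $(A,A')$ of admissible Lagrangians is \textbf{positive} if there are arbitrarily $C^\infty$-small Hamiltonians whose time-one maps make $A'$ transverse to $A$, with all intersection points of degree at least $1$.
\end{definition}

\begin{theorem}\label{thm:count}
There is a constant $C=C(M,c,R,b)$ with the following property. Let $V\geq1$, and let $A_1,\dots,A_k$ be admissible Lagrangians of volume at most $V$. If, for all $i\neq j$, at least one of the pairs $(A_i,A_j)$ and $(A_j,A_i)$ is positive, then $k\leq e^{CV^2}$.
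\end{theorem}

Section \ref{sec:prelim} collects the facts about gradings and sheaves that we need. In Section \ref{sec:double} we attach a sheaf to every admissible Lagrangian and prove a vanishing result for positive pairs. Theorem \ref{thm:count} is proved in Section \ref{sec:count}. In Section \ref{sec:special} we lift special Lagrangians to Euclidean space and prove Theorem A and Corollary \ref{cor:spheres}.

\section{Gradings and sheaves preliminaries}\label{sec:prelim}

Here we fix conventions. Our references are \cite{Sei00} for gradings and \cite{KS90} for sheaves.

\subsection{Gradings}\label{sec:gradings}
Consider a symplectic vector space with a compatible complex structure $J$ and a complex volume form $\Theta$. The \emph{phase} of a Lagrangian subspace $\ell$ is $\arg\Theta(\ell)\in\R/\pi\Z$, and a \emph{grading} of $\ell$ is a lift $\beta\in\R$ of the phase. If $\ell'$ is transverse to $\ell$, there is an orthonormal basis $e_k$ of $\ell$ such that $\ell'$ is spanned by the vectors $e^{i\alpha_k}e_k$, with $\alpha_k\in(0,\pi)$. The \emph{degree} of the graded pair is
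\begin{equation}\label{eq:degree}
\deg(\ell,\ell')=\frac1\pi\Big(\beta-\beta'+\sum_k\alpha_k\Big)\in\Z .
\end{equation}
It depends continuously on all the data, including $(J,\Theta)$, and so it is locally constant. Note that
\begin{equation}\label{eq:TY}
\beta\geq\beta'\quad\Longrightarrow\quad\deg(\ell,\ell')\geq1 .
\end{equation}
A grading of a Lagrangian submanifold is a continuous grading of its tangent spaces. Gradings are carried along isotopies by continuity. In $\C^M$ we use the standard pair $(i,dz_1\wedge\dots\wedge dz_M)$ unless another is specified.

Let $\ell,\ell'\subset\C^M$ be the graphs of symmetric matrices $S,S'$, graded by $\beta=\tr\arctan S-\pi d$ and $\beta'=\tr\arctan S'-\pi d'$, where $d,d'\in\Z$. Then
\begin{equation}\label{eq:index}
\deg(\ell,\ell')=d'-d+\ind(S'-S),
\end{equation}
where $\ind$ counts negative eigenvalues. Indeed, by deformation it suffices to check this for $S=0$ and $S'$ diagonal, where it is immediate.

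\subsection{Fronts and simple sheaves}\label{sec:fronts}
Put $N=\R^M\times\R/2c\Z$, with coordinates $(x,t)$, and $\cJ=T^*\R^M\times\R/2c\Z$, with the contact form $dt-\lambda$. We regard $\cJ$ as an open subset of the cosphere bundle of $N$ by sending $(x,\xi,t)$ to the ray of $dt-\xi\cdot dx$. Translation by $a$ in the variable $t$ is denoted by $T_a$. Every admissible $A$ has a primitive $t_A\colon A\to\R/2c\Z$ of $\lambda$, whose graph $\Lambda_A\subset\cJ$ is Legendrian. Since $A$ is embedded,
\begin{equation}\label{eq:gap}
\Lambda_A\cap T_a\Lambda_A=\emptyset\qquad\text{for }a\notin2c\Z .
\end{equation}

The \emph{front} of a closed Legendrian $\Lambda\subset\cJ$ is its image in $N$. A point of the front is a \emph{single sheet point} if, over a neighborhood of it, $\Lambda$ equals $\{(x,dh(x),h(x))\}$ for a smooth function $h$.

\begin{lemma}\label{lem:sard}
\begin{enumerate}
\item For two Lagrangians in $T^*\R^M$ with primitives $t,t'$, the values of $t-t'$ at the intersection points form a null set. In particular, a front contains no segment parallel to the $t$-axis.
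\item Almost every line in $N$ parallel to the $x_1$-axis meets the front of $\Lambda$ only in finitely many single sheet points, and does so transversally.
\end{enumerate}
\end{lemma}

\begin{proof}
Near an intersection point, both Lagrangians are graphs over a common Lagrangian plane. The values in (1) are then critical values of a smooth function, and Sard's theorem applies. For the second assertion of (1), take one of the Lagrangians to be a cotangent fiber.

For (2), choose the line to be a regular value of the map $\Lambda\to\R^{M-1}\times\R/2c\Z$ that forgets $x_1$ and $\xi$. At each preimage the front projection is an immersion transverse to the line, so $x$ is a local coordinate on $\Lambda$. Two such sheets through one point of $N$ have different $\xi$, hence meet in codimension two. Almost every line misses these intersections.
\end{proof}

Sheaves have coefficients in $\kk=\mathbb F_2$. We write $D^b(N)$ for the bounded derived category, $\MS(F)$ for the microsupport, and $\MS^\infty(F)$ for its image in the cosphere bundle. Push-forward by $T_a$ is again denoted by $T_a$.

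Suppose that $\MS^\infty(F)=\Lambda$ and that $F$ is simple along $\Lambda$ \cite[Definition 7.5.4]{KS90}. Near a single sheet point there is a distinguished triangle
\begin{equation}\label{eq:sheet}
\kk_{\{t\geq h(x)\}}[-d]\longrightarrow F\longrightarrow(\text{a constant complex})\xrightarrow{+1}
\end{equation}
for an integer $d$. The shift of a simple sheaf changes according to the Maslov index \cite[Proposition 7.5.6]{KS90}. In our notation, this says that $F$ determines a grading $\beta_F$ of the Lagrangian projection of $\Lambda$, which at single sheet points is
\begin{equation}\label{eq:betaF}
\beta_F=\tr\arctan(\operatorname{Hess}h)-\pi d .
\end{equation}
The sign can be checked on the sheaf $\kk_{\{-x^{3/2}\leq t<x^{3/2}\}}$, which has $d=0$ on the lower branch and $d=1$ on the upper one.

\subsection{Translation morphisms}\label{sec:translation}
On the universal cover $\widetilde N=\R^M\times\R$, choose linear coordinates $y_k=t+l_k(x)$, $0\leq k\leq M$, such that every covector $dt-\xi\cdot dx$ with $|\xi|\leq R$ is a nonnegative combination of the $dy_k$. Order $\widetilde N$ coordinatewise. Since $T_a$ adds $a$ to every coordinate, we write $T_ay=y+a$.

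Let $\cD\subset D^b(N)$ be the full subcategory of complexes whose microsupport consists of nonnegative combinations of the $dy_k$. Let $\widetilde N_\gamma$ be $\widetilde N$ with the topology formed by the open lower sets, and let $\phi\colon\widetilde N\to\widetilde N_\gamma$ be the identity map. We identify sheaves on $N$ with $\Z$-equivariant sheaves on $\widetilde N$. By \cite[Propositions 3.5.3 and 5.2.3]{KS90}, every bounded complex of the form $\phi^{-1}G$ lies in $\cD$, and
\[
\phi^{-1}R\phi_*F\xrightarrow{\ \cong\ }F\qquad\text{for }F\in\cD .
\]
These statements hold equivariantly, since both functors commute with forgetting the action.

If $f\geq g$ are continuous maps from a space to $\widetilde N_\gamma$, then $f^{-1}(U)\subset g^{-1}(U)$ for all open $U$. This gives a natural morphism
\begin{equation}\label{eq:order}
f^{-1}G\longrightarrow g^{-1}G ,
\end{equation}
compatible with composition of inequalities. Taking $f(y)=y$, $g(y)=y-a$ and $G=R\phi_*F$, we obtain Tamarkin's natural transformations
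\[
\tau_a(F)\colon F\longrightarrow T_aF,\qquad F\in\cD,\quad a\geq0 .
\]
By naturality, any presentation $F=\phi^{-1}G$ gives the same morphism.

\subsection{Families}
Let $I$ be an open interval with coordinate $u$, and let $p\colon N\times I\to N$ and $q\colon N\times I\to I$ be the projections. A \emph{family} is an object $\cG\in D^b(N\times I)$ whose support is proper over $I$ and whose microsupport contains no nonzero multiple of $du$. We write $\cG_u$ for its slices, and $\Sigma_u$ for the set of rays spanned by the $T^*N$-components of the nonzero covectors of $\MS(\cG)$ over $N\times\{u\}$.

Families arise from the theorem of Guillermou, Kashiwara and Schapira \cite[Theorem 3.7 and Proposition 3.12]{GKS12}. A compactly supported contact isotopy $\Phi_u$ of $\cJ$ acts on $D^b(N)$ by equivalences. If $F$ has compact support and is simple along $\Lambda=\MS^\infty(F)$, then the complexes $\Phi_uF$ are the slices of a simple family with $\Sigma_u=\Phi_u\Lambda$, whose microsupport is the conic Lagrangian traced out by the isotopy. A family with this microsupport is determined by any one slice. The gradings $\beta_{\Phi_uF}$ vary continuously.

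\begin{lemma}\label{lem:family}
Let $F\in D^b(N)$, and let $\cG$ be a family such that $\MS(p^{-1}F)\cap\MS(\cG)$ lies in the zero section. Put $\cK=R\mathcal Hom(p^{-1}F,\cG)$ and $\cH=Rq_*\cK$.
\begin{enumerate}
\item A covector $\upsilon\,du$ with $\upsilon\neq0$ lies in $\MS(\cK)$ only if, over the same point, $\eta+\upsilon\,du\in\MS(\cG)$ for some nonzero $\eta\in\MS(F)$.
\item For $a<a'$ in $I$, the fibers of the restriction maps
\[
\RHom(F,\cG_a)\longleftarrow\RHom(F,Rp_*\cG_{N\times[a,a']})\longrightarrow\RHom(F,\cG_{a'})
\]
are $R\Gamma_{[a,a')}(I;\cH)$ and $R\Gamma_{(a,a']}(I;\cH)$, respectively.
\item Both maps are isomorphisms if $\Sigma_u\cap\MS^\infty(F)=\emptyset$ for all $u\in[a,a']$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Proposition 5.4.14]{KS90}, we have $\MS(\cK)\subset\MS(\cG)-\MS(p^{-1}F)$. This gives (1). Since $\pm du\notin\MS(\cG)$, the same proposition gives
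\[
\cG_{N\times(a,a']}\cong R\Gamma_{N\times[a,a')}\cG,\qquad
\cG_{N\times[a,a')}\cong R\Gamma_{N\times(a,a']}\cG .
\]
Applying $\RHom(p^{-1}F,\cdot)$ proves (2). Under the assumption of (3), part (1) and the estimate for proper direct images \cite[Proposition 5.4.4]{KS90} show that $\cH$ is locally constant near $[a,a']$. Both fibers therefore vanish.
\end{proof}

\begin{lemma}\label{lem:translate}
Let $F\in D^b(N)$, and let $F'\in\cD$ have compact support. If $T_s\MS^\infty(F')$ misses $\MS^\infty(F)$ for all $s\in[a,a']$, then $\tau_{a'-a}$ induces an isomorphism
\[
\RHom(F,T_aF')\longrightarrow\RHom(F,T_{a'}F').
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:family} to the family $\cG_s=T_sF'$ over a small neighborhood of $[a,a']$. The inequality $y-a\geq y-s$ on $\widetilde N\times[a,a']$ gives, by \eqref{eq:order}, a morphism $T_aF'\to Rp_*\cG_{N\times[a,a']}$. Its compositions with the two restrictions are the identity and $\tau_{a'-a}$.
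\end{proof}

\section{The sheaf of an admissible Lagrangian}\label{sec:double}

An admissible Lagrangian may have obstructed Floer theory. Two parallel copies of its Legendrian lift nevertheless support a sheaf, and \eqref{eq:gap} lets us keep the copies a fixed distance apart.

\subsection{Doubling}
We use the following theorem of Guillermou \cite[Parts 10 and 11]{Gui23}. His construction is local on the base. It is carried out for circle-valued primitives in \cite{AsI23}, and on arbitrary manifolds in \cite{NS20} and \cite[Section 4]{KL22}.

\begin{theorem}[Doubling]\label{thm:doubling}
Let $\Lambda\subset\cJ$ be a closed real analytic Legendrian with finite-to-one front projection and vanishing Maslov class. There are $u_0>0$ and a simple family $\cF$ over $(0,u_0)$, with coefficients in $\mathbb F_2$, whose microsupport off the zero section consists of the positive multiples of
\begin{equation}\label{eq:movie}
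dt-\xi\cdot dx\ \text{ at }(x,t,u),\qquad dt-\xi\cdot dx-du\ \text{ at }(x,t+u,u),
\end{equation}
for $(x,\xi,t)\in\Lambda$. The slice $\cF_u$ is supported in the union of the fronts of $T_s\Lambda$, $0\leq s\leq u$.
\end{theorem}

Over $\mathbb F_2$, the Maslov class is the only obstruction to a global simple microlocal sheaf on $\Lambda$. The last assertion reflects the local form of $\cF_u$, which is the fiber of $G\to T_uG$ for a locally defined sheaf $G$ with $\MS^\infty(G)\subset\Lambda$.

\begin{proposition}\label{prop:sheaf}
Let $(A,\beta)$ be admissible and $\Lambda=\Lambda_A$. There is a simple family $\cF^A$ over $(0,3c/2)$, with microsupport \eqref{eq:movie}, such that:
\begin{enumerate}
\item the slice $\cF^A_u$ induces the grading $\beta$ on $\Lambda$ and $\beta-\pi$ on $T_u\Lambda$;
\item if $F\in D^b(N)$ and $\MS^\infty(F)\cap\Lambda=\emptyset$, then $\RHom(F,\cF^A_u)=0$ for all small $u>0$.
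\end{enumerate}
\end{proposition}

\begin{proof}
A compactly supported Hamiltonian isotopy lifts to a contact isotopy of $\cJ$ commuting with translations. The induced equivalences preserve all the assertions. By general position and real analytic approximation of Legendrians (see \cite[Chapter 6]{CE12}), we may therefore assume that Theorem \ref{thm:doubling} applies to $\Lambda$. By \eqref{eq:gap}, the sets $\Lambda\cup T_u\Lambda$, $0<u<2c$, form an isotopy of embedded Legendrians. Hence \cite{GKS12} extends the family to $(0,3c/2)$.

Since $\Lambda$ is connected, a shift of the family induces $\beta$ on $\Lambda$. The front projection is finite-to-one, so it is somewhere an immersion, and the proof of Lemma \ref{lem:sard}(2) provides a single sheet point. Near this point and for small $u$, the support condition forces $\cF^A_u\cong\kk_{\{h\leq t<h+u\}}[-d]$. The integer in \eqref{eq:sheet} is then $d$ on the lower sheet and $d+1$ on the upper one. Part (1) follows by continuity.

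For (2), we first claim that, given $\eta>0$, we have $\tau_\eta(\cF^A_u)=0$ for small $u$. Let $m$ bound the number of nonzero cohomology sheaves of the slices. By Lemma \ref{lem:sard}(1) and compactness, for small $u$ the support of $\cF^A_u$ contains no segment of length $\eta/m$ parallel to the $t$-axis. Then $\tau_{\eta/m}$ vanishes on each cohomology sheaf, because on every stalk it factors through a zero stalk. If $\tau_a$ and $\tau_{a'}$ vanish on the two outer terms of a distinguished triangle in $\cD$, then $\tau_{a+a'}$ vanishes on the middle term, by naturality. The claim follows using the truncation triangles, which lie in $\cD$ because $\phi^{-1}$ is exact.

Now choose $\eta$ such that $T_s\Lambda$ misses $\MS^\infty(F)$ for $0\leq s\leq2\eta$. For $u<\eta$, Lemma \ref{lem:translate} shows that $\tau_\eta$ induces an isomorphism from $\RHom(F,\cF^A_u)$ to $\RHom(F,T_\eta\cF^A_u)$. For small $u$ this isomorphism is zero, which proves (2).
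\end{proof}

\begin{definition}
The \textbf{sheaf of $A$} is $F_A=\cF^A_c\in\cD$.
\end{definition}

It has compact support and is locally constant off its front. Hence it vanishes on $\{|x|\geq R\}$.

\begin{lemma}\label{lem:nonzero}
For $0<a<c$, we have $\tau_a(F_A)\neq0$.
\end{lemma}

\begin{proof}
Write $F_A=\phi^{-1}G$. A nonzero cohomology class of a stalk $G_y$ comes from an open lower set containing $y$. That set contains $y+s$ for small $s>0$, so the class lies in the image of $G_{y+s}\to G_y$. Thus $\tau_s(F_A)\neq0$ for small $s$. By \eqref{eq:gap}, the set $\MS^\infty(F_A)=\Lambda_A\cup T_c\Lambda_A$ is disjoint from its translate by any number in $(0,c)$. Lemma \ref{lem:translate}, applied on $[s,a]$, completes the proof.
\end{proof}

\subsection{Vanishing for positive pairs}

\begin{proposition}\label{prop:vanishing}
If $(A,A')$ is positive, then $\Hom(F_A,T_aF_{A'})=0$ for almost every $a\in\R$.
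\end{proposition}

\begin{proof}
By Lemma \ref{lem:sard}(1), for almost every $a$ the sets $\MS^\infty(F_A)$ and $T_a\MS^\infty(F_{A'})$ are disjoint. Fix such an $a$. After translating $\Lambda_{A'}$ and $\cF^{A'}$, we may assume that $a=0$.

\emph{General position.} By Lemma \ref{lem:family}(3), a small Hamiltonian perturbation of $A'$, applied also to $\cF^{A'}$, does not change $\RHom(F_A,F_{A'})$. So we may assume that $A$ and $A'$ are transverse and that all intersection points have degree at least $1$.

Next we apply one small Hamiltonian diffeomorphism to both Lagrangians and their sheaves. We arrange that, for every $z\in A\cap A'$, the cotangent fiber through $z$ is transverse to $A$ and $A'$, and that the values of $t_A$ and $t_{A'}$ on this fiber are pairwise distinct modulo $c$. The first condition is achieved by a generic linear symplectic map, suitably cut off. The second is achieved by small Hamiltonians that are constant near each of the finitely many points involved. The two values at a common point of $A$ and $A'$ are already distinct modulo $c$, by disjointness.

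\emph{Reduction to tangencies.} Put $F=F_A$ and $\cG=\cF^{A'}$. We follow $\RHom(F,\cG_u)$ as $u$ increases to $c$. It vanishes for small $u$, by Proposition \ref{prop:sheaf}(2). Lemma \ref{lem:family} applies, because $\Lambda_{A'}$ misses $\MS^\infty(F)$ and the other covectors in \eqref{eq:movie} have a nonzero $du$-component.

By Lemma \ref{lem:family}(1), the covector $du$ never lies in $\MS(\cK)$. The covector $-du$ lies in it only at the finitely many \emph{tangencies} $(y,u)$, where $T_u\Lambda_{A'}$ meets $\Lambda_A\cup T_c\Lambda_A$ over $y$. No tangency has $u=c$. Suppose that $u_*\in(u_-,u_+)$ is the only parameter of a tangency in $[u_-,u_+]$. The microlocal Morse lemma \cite[Corollary 5.4.19]{KS90} and proper base change give
\[
R\Gamma_{[u_-,u_+)}(I;\cH)=0,\qquad
R\Gamma_{(u_-,u_+]}(I;\cH)\cong\bigoplus_y\big(R\Gamma_{\{u\leq u_*\}}\cK\big)_{(y,u_*)},
\]
where the sum runs over the tangencies at $u_*$. By Lemma \ref{lem:family}(2), there is a distinguished triangle
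\begin{equation}\label{eq:jump}
\RHom(F,\cG_{u_-})\to\RHom(F,\cG_{u_+})\to\bigoplus_yW_y\xrightarrow{+1},
\end{equation}
where $W_y=\big(R\Gamma_{\{u\leq u_*\}}\cK\big)_{(y,u_*)}[1]$. It remains to show that every $W_y$ is concentrated in degrees at least $1$.

\emph{The local computation.} By general position, $y$ is a single sheet point for both $F$ and $\cG_{u_*}$. Translate $u_*$ to $0$. The constant terms in \eqref{eq:sheet} contribute nothing to $W_y$, by the estimate in Lemma \ref{lem:family}(1). We may thus replace $F$ and $\cG$ by
\[
\kk_{\{t\geq h(x)\}}[-d]\qquad\text{and}\qquad\kk_{\{t\geq h'(x)+u\}}[-d'].
\]
Here $h'-h$ has a nondegenerate critical point with value $0$, say of index $\iota$. Choose coordinates centered at $y$ in which $h=0$ and $h'$ is a quadratic form $Q$. By \cite[Proposition 5.4.14]{KS90},
\[
\cK\cong\kk_{\{t>0,\ t\geq Q(x)+u\}}[d-d'].
\]
Its stalk at the origin is zero. Hence $W_y$, up to the shift $[d-d']$, is the cohomology near the origin of the pair
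\[
\big(\{u>0,\ t\geq\max(0,Q(x)+u)\},\ \{u>0,\ t=0,\ Q(x)\leq-u\}\big).
\]
The first space is contractible. The second is homotopy equivalent to $S^{\iota-1}$, and is empty if $\iota=0$. Therefore $W_y\cong\kk[-(d'-d+\iota)]$.

Let $z\in A\cap A'$ be the point corresponding to the tangency. The sheet of $\cG$ is graded by $\beta'-\pi$, and that of $F$ by $\beta$ or $\beta-\pi$. By \eqref{eq:degree}, \eqref{eq:index} and \eqref{eq:betaF}, the integer $d'-d+\iota$ equals $\deg(z)+1$ or $\deg(z)$. In either case it is at least $1$.

Induction using \eqref{eq:jump} now shows that $\RHom(F,\cG_c)$ has no cohomology in degrees at most $0$.
\end{proof}

\section{Counting admissible Lagrangians}\label{sec:count}

We now sample $F_A$ on a fixed grid. Crofton's inequality bounds the size of the sample, and Section \ref{sec:double} shows that the samples of a positive pair differ. The constants $C_0,C_1,\dots$ depend only on $M,c,R,b$.

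\subsection{Crofton's inequality}
For $y\in N$, let $r_A(y)$ be the total dimension of the cohomology of the stalk $(F_A)_y$.

\begin{lemma}\label{lem:crofton}
For almost every $y$, the cohomology of $(F_A)_y$ lies in degrees $[-C_0,C_0]$. Moreover,
\[
\int_Nr_A(y)\,dy\leq C_1\vol(A).
\]
\end{lemma}

\begin{proof}
Let $\nu(y)$ be the number of points of $\Lambda_A\cup T_c\Lambda_A$ lying over the line through $y$ parallel to the $x_1$-axis. Since $dt=\xi\cdot dx$ and $|\xi|<R$, the map from either copy of $A$ to the space of such lines has Jacobian bounded in terms of $M$ and $R$. The area formula gives
\[
\int_{\{|x|<R\}}\nu(y)\,dy\leq C_1\vol(A).
\]
Take a line as in Lemma \ref{lem:sard}(2). Along it, $F_A$ vanishes for $|x|\geq R$ and is locally constant away from the front. At each crossing the stalk changes by the cone of a morphism to or from a shift of $\kk$, as described by \eqref{eq:sheet}. By \eqref{eq:betaF} and Proposition \ref{prop:sheaf}(1), the integer $d$ there satisfies $|d|\leq b/\pi+M/2+1$. This bounds the degrees and gives $r_A\leq\nu$ on the line.
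\end{proof}

\subsection{Finite models}
Put $\delta=c/6$. The grid $\delta\Z^{M+1}$, in the coordinates $y_k$, is invariant under $T_{2c}$, so it defines a cubical decomposition of $N$. Let $\lfloor y\rfloor$ be the result of rounding every coordinate down to $\delta\Z$. For $w\in[0,\delta]^{M+1}$ set
\[
\rho_w(y)=\lfloor y\rfloor-w .
\]
This map is equivariant, order preserving and upper semicontinuous. It is therefore continuous as a map $\widetilde N_\gamma\to\widetilde N_\gamma$. It satisfies
\begin{equation}\label{eq:sandwich}
y\geq\rho_w(y)\geq y-2\delta .
\end{equation}

Let $\vol(A)\leq V$. Averaging over $w$ and using Lemma \ref{lem:crofton}, we choose $w=w(A)$ such that
\begin{equation}\label{eq:gridsum}
\sum_v r_A(v-w)\leq C_2V,
\end{equation}
where $v$ runs over the vertices of the grid in $N$, and such that all these stalks lie in degrees $[-C_0,C_0]$.

\begin{definition}
The \textbf{finite model} of $A$ is $E_A=\phi^{-1}\rho_w^{-1}R\phi_*F_A\in\cD$.
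\end{definition}

On the half-open cube $\{\lfloor y\rfloor=v\}$, the complex $E_A$ is constant with stalk $(F_A)_{v-w}$. Although $w$ depends on $A$, the cubes do not.

\begin{lemma}\label{lem:few}
For $V\geq1$, the finite models of admissible Lagrangians of volume at most $V$ fall into at most $e^{C_3V^2}$ isomorphism classes in $D^b(N)$.
\end{lemma}

\begin{proof}
All finite models are supported in one finite union of closed cubes, and are constructible with respect to one triangulation of it. By \cite[Theorem 8.1.11]{KS90}, such complexes form the bounded derived category of finite-dimensional representations of the face poset. The incidence algebra of this poset is a fixed finite-dimensional $\mathbb F_2$-algebra of finite global dimension.

By \eqref{eq:gridsum}, the cohomology modules of $E_A$ have total dimension at most $C_4V$, and they lie in a fixed range of degrees. Take their minimal projective resolutions and assemble them by mapping cones. This represents $E_A$ by a complex of projective modules, in a fixed range of degrees and of total dimension at most $C_5V$. The underlying graded module is determined by a bounded number of multiplicities, each at most $C_5V$. The differential is a matrix over $\mathbb F_2$ with at most $(C_5V)^2$ entries. The bound follows.
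\end{proof}

\begin{lemma}\label{lem:distinct}
If $(A,A')$ is positive, then $E_A\not\cong E_{A'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:order} and \eqref{eq:sandwich}, there are morphisms
\[
F_A\xrightarrow{\ i\ }E_A\xrightarrow{\ j\ }T_{2\delta}F_A,\qquad j\circ i=\tau_{2\delta}(F_A).
\]
Using Proposition \ref{prop:vanishing}, choose $a\in[2\delta,3\delta]$ with $\Hom(F_A,T_aF_{A'})=0$. For $w'=w(A')$ we have
\[
\rho_{w'}(y)\geq y-a\geq\rho_{w'}(y-a),
\]
so $\tau_a(E_{A'})$ factors through $T_aF_{A'}$.

Suppose that $E_A\cong E_{A'}$. By naturality, $\tau_a(E_A)$ also factors through $T_aF_{A'}$, and hence $\tau_a(E_A)\circ i=0$. Then
\[
\tau_{a+2\delta}(F_A)=T_a(j)\circ\tau_a(E_A)\circ i=0 .
\]
Since $a+2\delta\leq5\delta<c$, this contradicts Lemma \ref{lem:nonzero}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
By Lemma \ref{lem:distinct}, the complexes $E_{A_1},\dots,E_{A_k}$ are pairwise non-isomorphic. By Lemma \ref{lem:few}, $k\leq e^{C_3V^2}$. \hfill\qed

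\section{Special Lagrangians}\label{sec:special}

Assume now that $[\omega]$ is integral. We present $X$ as the reduction of a closed coisotropic submanifold of Euclidean space, in a way that respects gradings. Presentations of symplectic manifolds as reductions of Euclidean space go back to Gotay and Tuynman \cite{GT89}, and a related embedding method is used in \cite{NS20}. To make the leaves closed without creating a Maslov class, we use the following theorem of Ekholm, Eliashberg, Murphy and Smith.

\begin{theorem}[\cite{EEMS13}]\label{thm:EEMS}
There is a Lagrangian embedding of $S^1\times S^2$ in $\C^3$ with vanishing Maslov class.
\end{theorem}

\subsection{Lifting to Euclidean space}

\begin{proposition}\label{prop:lift}
There are a number $c>0$, a closed coisotropic submanifold $Z\subset\C^M$, and a fiber bundle $\pi\colon Z\to X$ with connected fibers and $\omega_0|_Z=\pi^*\omega$, such that:
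\begin{enumerate}
\item for every Bohr--Sommerfeld Lagrangian $L\subset X$, the periods of $\lambda$ on the Lagrangian $\widehat L=\pi^{-1}(L)$ lie in $2c\Z$;
\item there are a pair $(J_1,\Theta_1)$ on a neighborhood of $Z$, homotopic to the standard pair, and a function $\kappa\colon Z\to\R$, such that for every Lagrangian $L\subset X$ the $(J_1,\Theta_1)$-phase of $\widehat L$ at $z$ equals $\kappa(z)$ plus the $\Omega$-phase of $L$ at $\pi(z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varpi\colon P\to X$ be the fiber product of $Y$ with the unitary frame bundle of $X$. It is a principal bundle with connected structure group. Its vertical bundle is the trivial bundle with fiber the Lie algebra $\mathfrak g$, and $\varpi^*TX$ is a trivial complex bundle. We denote the pull-back of $\alpha$ to $P$ by the same letter.

Choose a connection $\mathcal A$ on $P$, and let $W$ be a small tubular neighborhood of $P\times\{0\}$ in $P\times\mathfrak g^*$, with the symplectic form $d(\alpha+\langle\mu,\mathcal A\rangle)$, $\mu\in\mathfrak g^*$. Then $P$ is coisotropic in $W$, and
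\[
TW|_P\cong\varpi^*TX\oplus(\mathfrak g\otimes\C),\qquad TP\cong\varpi^*TX\oplus\mathfrak g .
\]
The complex structure of $X$, the form $\Omega$ and a volume form on $\mathfrak g$ define a compatible complex structure and a complex volume form on $TW|_P$. Extend them over $W$. For this pair, the phase of $\varpi^{-1}(L)$ is the pull-back of the phase of $L$.

Embed $P$ in $\R^M$ and write $\alpha=-\sum\xi_k\,dx_k$ with functions $\xi_k$ on $P$. This embeds $P$ in $T^*\R^M$, with $\lambda|_P=-\alpha$ and $\omega_0|_P=d\alpha$. The inclusion of $TP$ extends to a symplectic bundle embedding $TW|_P\to T\C^M|_P$. Since $TW|_P$ is trivial, its symplectic complement is stably trivial. After increasing $M$, the complement is trivial of complex rank $3r$, with $r\geq1$. We obtain a symplectic bundle isomorphism
\begin{equation}\label{eq:iso}
T(W\times\C^{3r})|_{P\times\{0\}}\longrightarrow T\C^M|_P
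\end{equation}
that is the identity on $TP$.

Let $(J_1,\Theta_1)$ be the product of the pair on $W$ with the standard pair on $\C^{3r}$. Compatible complex structures form a contractible space. So the only obstruction to a homotopy between $(J_1,\Theta_1)$ and the standard pair, identified through \eqref{eq:iso}, is the homotopy class of a map $P\to S^1$. We remove it by composing \eqref{eq:iso} with the automorphism $\operatorname{diag}(g,1,\dots,1)$ of $\C^{3r}$, for a suitable $g\colon P\to S^1$.

By the Darboux--Weinstein theorem \cite{Wei71}, after shrinking $W$ the isomorphism \eqref{eq:iso} is induced by a symplectic embedding $W\times B\to\C^M$, where $B\subset\C^{3r}$ is a small ball. The homotopy of pairs extends over $W\times B$, which retracts to $P$. If $\lambda_B$ denotes the standard Liouville form on $B$, then $\lambda+\alpha-\lambda_B$ is closed on $P\times B$ and vanishes on $P\times\{0\}$. Hence it is exact.

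The Lagrangian of Theorem \ref{thm:EEMS} has a cyclic group of periods. For a large integer $k$, we can thus rescale it so that its periods lie in $k^{-1}\Z$ and its $r$-th power $K$ lies in $B$. Put
\[
Z=P\times K,\qquad2c=k^{-1},
\]
and let $\kappa$ be a grading of $K$, pulled back to $Z$. Then $\widehat L=\varpi^{-1}(L)\times K$, and (2) holds because phases add under products. If $L$ is Bohr--Sommerfeld, then $\alpha$ has integral periods on $\varpi^{-1}(L)$, and (1) follows.
\end{proof}

Let $L$ be special of phase $\theta\in[0,\pi)$. We grade $\widehat L$ by $\theta+\kappa$ with respect to $(J_1,\Theta_1)$. Fix a homotopy of pairs as in Proposition \ref{prop:lift}(2). It converts these gradings to standard ones and does not change degrees. The conversion adds a fixed continuous function on the bundle of Lagrangian planes, and this function is bounded over the compact set $Z$. Hence there are constants $R,b,C'$, independent of $L$, such that for every Bohr--Sommerfeld special Lagrangian $L$,
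\begin{equation}\label{eq:admissible}
\widehat L\text{ is admissible and }\vol(\widehat L)\leq C'\vol(L).
\end{equation}
The volume bound follows from the coarea formula for the fixed bundle $\pi$. We may assume that $C'\geq1$.

\subsection{Positivity}
The next lemma is the geometric step in the uniqueness argument of Thomas and Yau \cite{TY02}; see also \cite{IJO16} for non-transverse intersections. We give a direct proof in the form that we need.

\begin{lemma}\label{lem:positive}
Let $L\neq L'$ be Bohr--Sommerfeld special Lagrangians with phases $\theta\geq\theta'$. Then $(\widehat L,\widehat{L'})$ is positive.
\end{lemma}

\begin{proof}
Write $\Omega|_{L'}=e^{i\theta'}\varrho\,d\vol$ with $\varrho>0$, for the appropriate orientation. Under a Hamiltonian deformation of $L'$ with initial velocity $J\nabla f$, the derivative of $\Omega|_{L'}$ is
\[
d(\iota_{J\nabla f}\Omega)|_{L'}=ie^{i\theta'}\operatorname{div}(\varrho\nabla f)\,d\vol .
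\]
The derivative of the phase is therefore $\varrho^{-1}\operatorname{div}(\varrho\nabla f)$.

Since $L$ and $L'$ are distinct, closed and connected, $L\cap L'$ is a proper closed subset of $L'$. Choose $g\in C^\infty(L')$ equal to $-1$ near this subset, with $\int g\varrho\,d\vol=0$. Solve $\operatorname{div}(\varrho\nabla f)=\varrho g$, and let $L'_s$ be a corresponding Hamiltonian deformation. Its grading is $\theta'+sg+O(s^2)$. For small $s>0$, this is strictly less than $\theta$ at every point of $L\cap L'_s$.

Pull the Hamiltonian back to $Z$ and extend it to a compactly supported function on $\C^M$. Its flow preserves $Z$ and covers the flow on $X$, so it moves $\widehat{L'}$ to $\widehat{L'_s}$. At every point of $\widehat L\cap\widehat{L'_s}$, the $(J_1,\Theta_1)$-grading of $\widehat{L'_s}$ is strictly less than that of $\widehat L$, since the terms $\kappa$ agree. By compactness, the strict inequality survives a further small Hamiltonian perturbation that makes the two Lagrangians transverse. By \eqref{eq:TY}, all intersection points then have degree at least $1$. Both perturbations can be taken arbitrarily small.
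\end{proof}

\subsection{Proof of Theorem A}
Let $L_1,\dots,L_k$ be distinct Bohr--Sommerfeld special Lagrangians of volume at most $V$. By \eqref{eq:admissible}, their lifts are admissible for fixed $M,c,R,b$ and have volume at most $C'V$. By Lemma \ref{lem:positive}, any two of the lifts form a positive pair in at least one order. Theorem \ref{thm:count} gives $k\leq e^{C(C'V)^2}$. \hfill\qed

\subsection{Proof of Corollary \ref{cor:spheres}}
Rescaling $\omega$ does not change which submanifolds are special Lagrangian. We may therefore assume that $[\omega]$ is integral, choose $Y$, and then replace $(\omega,Y)$ by $(m\omega,Y^{\otimes m})$. The holonomy of $Y|_L$ is a homomorphism $H_1(L;\Z)\to\R/\Z$. So every Lagrangian with $m\cdot H_1(L;\Z)=0$ is Bohr--Sommerfeld for $Y^{\otimes m}$.

Let $\varrho>0$ be the absolute value of $\Omega$ on unitary frames. If $L$ is special and represents the class $\sigma$, then
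\[
(\min_X\varrho)\vol(L)\leq\int_L\varrho\,d\vol=\big|\langle[\Omega],\sigma\rangle\big| .
\]
The volumes of the special Lagrangians in the class $\sigma$ are thus bounded, and Theorem A applies. \hfill\qed

\end{document}
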